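\documentclass{amsart}
\usepackage{amssymb,mathtools,enumitem,tikz-cd,hyperref}

\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\newtheorem{introcor}[introthm]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{question*}{Question}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\NN}{\mathbb N}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\FF}{\mathbb F}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\bC}{\mathbf C}
\newcommand{\st}{\mathrm{st}}
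\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\supp}{supp}
\numberwithin{equation}{section}

\begin{document}

\title[Classification of QCA Representations]{$K$-Theoretic Classification of QCA Representations of Finite Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Ji and Yang attach a $K$-theory class to each action of a group by quantum cellular automata (QCA), and show that for a finite group this class obstructs stable linearization. We prove that it is the only obstruction. More precisely, the class determines a QCA representation of a finite group up to stable conjugacy, and every class occurs. This holds over any field and in the unitary case, on every space of finite asymptotic dimension, and so on $\ZZ^n$ for all $n$. The conjecture of Tu, Long and Else that blend equivalence implies stable conjugacy for finite groups follows. The main step identifies the $K$-theory of symmetric QCA with a component of a homotopy fixed point space.
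\end{abstract}

\maketitle
\renewcommand\contentsname{Table of Contents}
\tableofcontents

\section{Introduction}

\subsection{Anomalies and Linearization}
Early in their study of lattice anomalies~\cite{TLE}, Tu, Long and Else write:
\begin{quote}
\centering
``We conjecture, however, that blend equivalence implies conjugacy equivalence for \emph{finite} groups.''
\end{quote}
In particular, a finite symmetry that can be cut off along a wall should be an onsite symmetry in disguise. We first recall the setting.\\

\noindent\textbf{One Site.} An action of $G$ on a matrix algebra over a field $\FF$ is a projective representation, and it has a class in $H^2(G;\FF^\times)$. This class vanishes exactly when the action lifts to a linear representation. If $G$ is finite, every class occurs.\\

\noindent\textbf{Many Sites.} A spin system on a metric space $X$ is a function $q\colon X\to\ZZ_{>0}$ that exceeds $1$ at only finitely many points of each bounded set. Its observables form the algebra $\cA(X,q)=\bigotimes_x M_{q(x)}(\FF)$. A \emph{quantum cellular automaton} (QCA) is an automorphism of this algebra that enlarges supports by a bounded distance. These form a group $\cQ(X,q)$, and a \emph{QCA representation} is a homomorphism $\varphi\colon G\to\cQ(X,q)$. In the \emph{unitary case} one takes $\FF=\mathbb C$ and uses only $*$-automorphisms and unitary representations.

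A QCA representation is \emph{linearly onsite} if it acts at each point by conjugation with a linear representation. We call $\varphi$ and $\varphi'$ \emph{stably conjugate} if
\[
\beta\,(\varphi\otimes\rho)\,\beta^{-1}=\varphi'\otimes\rho'
\]
for some linearly onsite $\rho,\rho'$ and some QCA $\beta$. Stable conjugacy classes form a commutative monoid $\Rep_G(X)$ under tensor product. Its identity element is the class of \emph{stably linearizable} representations.

Ji and Yang~\cite{JYa} construct a connected infinite loop space $K(\bC(X))_1$ from the category of spin systems. They identify it with the plus-construction $B\cQ(X)^+$, where $\cQ(X)=\operatorname{colim}_q\cQ(X,q)$. We use the same notation for the unitary version. A QCA representation therefore induces a map
\[
\varphi^{\st}\colon BG\longrightarrow K(\bC(X))_1 ,
\]
whose homotopy class is additive under tensor product.

\begin{theorem}[{\cite[Theorem A]{JYb}}]\label{thm:JY}
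If $G$ is finite, or just rationally acyclic, and $\varphi$ is stably linearizable, then $\varphi^{\st}$ is null-homotopic.
\end{theorem}

Comparison with the case of one site leaves the following open.

\begin{question*}[Completeness and Realization]
Let $G$ be finite. Does the vanishing of $[\varphi^{\st}]$ make $\varphi$ stably linearizable? Does every homotopy class come from a QCA representation?
\end{question*}

\subsection{Homotopy Fixed Points and Classification}
We answer both questions affirmatively when $X$ has finite asymptotic dimension, a condition that holds for $\ZZ^n$ and all of its subsets. As in~\cite{JYa,JYb}, our spaces contain a coarsely dense locally finite subspace, and local dimensions, including those of ancillas, are finite but need not be uniformly bounded.\\

\noindent\textbf{Classification.} Our main result is the following.

\begin{introthm}\label{thm:A}
Let $G$ be a finite group and let $X$ have finite asymptotic dimension. Over any field, and in the unitary case, the map
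\[
\Rep_G(X)\longrightarrow [BG,K(\bC(X))_1],\qquad \varphi\longmapsto[\varphi^{\st}],
\]
is an isomorphism of abelian groups. In particular, $\varphi$ is stably linearizable if and only if $\varphi^{\st}$ is null-homotopic.
\end{introthm}

Ji and Yang remark that they do not expect Theorem~\ref{thm:JY} to have a converse. For infinite rationally acyclic groups it indeed has none (Example~\ref{ex:infinite}), so $G$ must be assumed finite here. We do not know whether the hypothesis on $X$ can be dropped.\\

\noindent\textbf{Homotopy Fixed Points.} Let $\Gamma(X)$ be the total QCA group formed with ancillas that carry trivial and regular representations of $G$. The fixed subgroup $\Gamma(X)^G$ consists of the symmetric QCA. Theorem~\ref{thm:A} rests on the solution of a homotopy limit problem, in the sense of~\cite{Tho}, for this group.

\begin{introthm}\label{thm:B}
Under the hypotheses of Theorem~\ref{thm:A}, the natural map
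\[
B\bigl(\Gamma(X)^G\bigr)^+\longrightarrow \Map\bigl(BG,K(\bC(X))_1\bigr)
\]
is a weak equivalence onto the component of the constant map.
\end{introthm}

The idea is to let a QCA depend locally on a classical configuration $\omega\in G^X$. On a union of well separated bounded pieces, reading $\omega$ at one point of each piece exhibits the group of such QCA as a coinduced $G$-group. For coinduced groups the statement is formal. Finite asymptotic dimension covers $X$ by finitely many such unions, and a Mayer--Vietoris argument combines them. Finally, we store $\omega$ in regular ancillas to return to ordinary QCA.\\

\noindent\textbf{Lattice Anomalies.} Two QCA representations on $\ZZ^n$ are \emph{blend equivalent} if a third agrees with the first far to the left and with the second far to the right. In~\cite{TLE}, a lattice anomaly is by definition a blend equivalence class.

\begin{introcor}\label{cor:C}
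Let $G$ be finite and $n\geq1$. Two QCA representations of $G$ on $\ZZ^n$ are blend equivalent if and only if they are stably conjugate. The group of lattice anomalies is isomorphic to $[BG,K(\bC(\ZZ^n))_1]$.
\end{introcor}

The first assertion is the conjecture quoted above. The group in the second is the reduced cohomology $\mathbb{QCA}^{n+1}(BG)$ with coefficients in the QCA spectrum of~\cite{JYa}. With that model of the spectrum, this proves for finite groups the classification by generalized cohomology that is also conjectured in~\cite{TLE}.\\

\noindent\textbf{Computations.} In low dimensions the homotopy groups are known, and the classification becomes explicit.

\begin{introcor}\label{cor:D}
Let $G$ be finite. In the unitary case,
\[
\Rep_G(\ZZ^2)\cong H^2(G;\QQ_{>0})\oplus H^4(G;U(1)),
\]
and there is an exact sequence
\[
0\to H^3(G;\QQ_{>0})\oplus H^5(G;U(1))\to\Rep_G(\ZZ^3)\to\Hom\bigl(G,\cQ(\ZZ^3)^{\mathrm{ab}}\bigr).
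\]
\end{introcor}

In Section~\ref{sec:computations} we also show that stable linearizability is detected on Sylow subgroups, and we classify symmetric QCA modulo symmetric circuits.\\

The closest earlier results are those of Seifnashri and Shirley~\cite{SS} and of Bols, De~Roeck, De~Wilde and Carvalho~\cite{BDDCa}. They settle the unitary case on $\ZZ$, where the Else--Nayak index~\cite{EN} in $H^3(G;U(1))$ is a complete invariant. On $\ZZ^2$, obstructions in degrees two and four are constructed in~\cite{KXa,KS,SZJL,TLE}. Kapustin and Xu~\cite{KXb} show that these two exhaust their \v Cech-theoretic anomaly, and Xue~\cite{Xue} gives a criterion for gauging in terms of their vanishing. In arbitrary dimension, \cite{CGT,JYb,KXb} give necessary conditions for linearization. To our knowledge, sufficiency and realization in arbitrary dimension were open.

Several of our tools are borrowed. Gates controlled by regular ancillas come from the one-dimensional disentangler of~\cite{SS}, and their role resembles that of the Rokhlin property~\cite{Izu}. The swap trick is from~\cite{ANW,FHH}. Delooping by a swindle goes back to~\cite{Wag,PW} and is carried out for QCA in~\cite{JYa,Lud}. The use of a whole sequence of covers follows controlled $K$-theory~\cite{RTY}, and the uniform vanishing in Section~\ref{sec:descent} is modeled on~\cite{MNN}.

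\section{QCA Groups with Symmetry}\label{sec:groups}

Unless stated otherwise, $G$ is a nontrivial finite group. We treat the algebraic and unitary cases together; in the latter, every gate we construct is unitary. We write $B_r(x)$ for a closed ball and $U^{+r}=\bigcup_{x\in U}B_r(x)$. Products carry the maximum metric. A space is \emph{locally finite} if its bounded subsets are finite.

\begin{defn}\label{def:asdim}
The space $X$ has \emph{asymptotic dimension at most $d$} if for every $L>0$ it is covered by families $\cP_0,\dots,\cP_d$ of uniformly bounded nonempty sets, called \emph{pieces}, such that distinct pieces in the same family are at distance greater than $L$.
\end{defn}

Finiteness of the asymptotic dimension passes to subspaces. Taking products of pieces shows that it also passes from $X$ to $X\times\ZZ$.

\subsection{Sites and Swaps}
It is convenient to have all ancillas present from the start. Let $I=I_0\sqcup I_1$, where $I_0=\{1,2,\dots\}$ and $I_1$ is countably infinite. For $i\in I_0$, let $V_i$ be the trivial representation of dimension $d_i\geq2$, with each such dimension occurring infinitely often. For $i\in I_1$, let $V_i=\FF[G]$ be the left regular representation.

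A \emph{site} is a pair $(x,i)\in X\times I$. It lies \emph{over} $x$, and its \emph{type} is $V_i$. A set of sites is \emph{thin} if only finitely many of its members lie over each bounded set. For a set of sites $S$, put
\[
\cA_S=\bigotimes_{(x,i)\in S}\End(V_i),\qquad \cA=\cA_{X\times I},\qquad \cA_x=\cA_{\{x\}\times I}.
\]
The commutant of $\cA_S$ in $\cA$ is the algebra of the complementary set of sites. The representations $V_i$ give an onsite action $\lambda$ of $G$ on $\cA$.

The \emph{support} of an automorphism $\alpha$ of $\cA$ is the set of sites whose algebra $\alpha$ does not fix pointwise. If $\supp\alpha\subset S$, then $\alpha$ preserves $\cA_S$, as one sees by taking commutants. We say that $\alpha$ has \emph{spread at most $\ell$} if $\alpha(\cA_x)$ lies over $B_\ell(x)$ for all $x$. The same bound then holds for $\alpha^{-1}$, since $\alpha^{-1}(\cA_x)$ commutes with $\cA_y$ whenever $y\notin B_\ell(x)$.

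\begin{defn}
Let $\Gamma(X)$ be the group of automorphisms of $\cA$ with finite spread and thin support. It is a $G$-group under $g(\alpha)=\lambda_g\alpha\lambda_g^{-1}$. Let $\Gamma_0(X)\subset\Gamma(X)^G$ be the subgroup of elements supported in $X\times I_0$.
\end{defn}

Spin systems of the form $q(x)=d_1d_2\cdots d_{m(x)}$ are cofinal under divisibility. Hence $\Gamma_0(X)$ is the total QCA group $\cQ(X)$.

Suppose that a bijection between two disjoint thin sets preserves dimensions and moves sites a bounded distance. Exchanging the corresponding tensor factors gives an involution in $\Gamma(X)$, which we call a \emph{swap}. It is $G$-invariant if the bijection preserves types. It is \emph{vertical} if the bijection preserves both types and underlying points. Since each type occurs infinitely often, a vertical swap can move any thin set off any larger thin set.

\subsection{QCA Representations as Cocycles}
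For a $G$-group $H$, a \emph{cocycle} is a map $z\colon G\to H$ with $z_{gh}=z_g\,g(z_h)$. The set $H^1(G;H)$ consists of cocycles modulo the relation $z_g\sim b^{-1}z_g\,g(b)$, for $b\in H$. When $H=\Gamma(X)$, a cocycle defines an action $g\mapsto z_g\lambda_g$ on $\cA$. Two cocycles are equivalent exactly when their actions are conjugate by an element of $\Gamma(X)$.

We \emph{place} a QCA representation $\varphi\colon G\to\cQ(X,q)$ by choosing a trivial site of dimension $q(x)$ over each $x$ with $q(x)>1$. This turns $\varphi$ into a homomorphism $G\to\Gamma_0(X)$, and hence into a cocycle. By the Skolem--Noether theorem at each point, any other unital embeddings of the algebras $M_{q(x)}(\FF)$ into the trivial sites over $x$ give a homomorphism conjugate to it in $\Gamma_0(X)$. In particular, a placement represents $\varphi^{\st}$.

\begin{prop}\label{prop:cocycle}
Placement induces a bijection $\Rep_G(X)\to H^1(G;\Gamma(X))$.
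\end{prop}

\begin{proof}
For a linear representation $(V,\rho)$, the operator $v\otimes h\mapsto\rho_h^{-1}v\otimes h$ on $V\otimes\FF[G]$ conjugates the diagonal action to the action on the second factor alone. This is Fell absorption. Let $z$ be a cocycle, and place a linearly onsite $\rho$ away from the support of $z$. Applying Fell absorption at each site of $\rho$, with an unused regular site over the same point, gives
\begin{equation}\label{eq:fell}
(z_g\rho_g)_{g\in G}\sim(z_g)_{g\in G}.
\end{equation}
Hence the map is well defined.

Suppose that $b\in\Gamma(X)$ conjugates the action $\varphi\lambda$ to $\varphi'\lambda$. Choose a thin set $S$ containing $\supp b$ and both placements. On $\cA_S$ the two actions have the form $\varphi\otimes\rho$ and $\varphi'\otimes\rho'$, where $\rho$ and $\rho'$ are restrictions of $\lambda$. Thus $\varphi$ and $\varphi'$ are stably conjugate, and the map is injective.

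Now let $z$ be a cocycle, supported in a thin set $S$. The restriction $\theta$ of $z\lambda$ to $\cA_S$ is a QCA representation. Put a copy of it on a set $S'$ of trivial sites, disjoint from $S$ and matching $S$ in points and dimensions. The action associated with this copy is $\lambda$ on $S$ and $\theta$ on $S'$. Swapping $S$ with $S'$ turns it into $\theta$ on $S$ and a linearly onsite action on $S'$. By~\eqref{eq:fell}, its cocycle is equivalent to $z$.
\end{proof}

\subsection{Controlled QCA}
Put $\Omega=G^X$, with $G$ acting by $(g\omega)(x)=g\,\omega(x)$. Loop spaces will be written $\mathbf\Omega$.

\begin{defn}\label{def:controlled}
Let $X$ be locally finite. A \emph{controlled QCA} is a function $\alpha\colon\Omega\to\Gamma(X)$ such that:
\begin{enumerate}[leftmargin=*]
\item the $\alpha(\omega)$ have a common bound on their spread, and the set $\supp\alpha=\bigcup_\omega\supp\alpha(\omega)$ is thin;
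\item for some $r$, called a \emph{range} of $\alpha$, the restriction of $\alpha(\omega)$ to each $\cA_x$ depends only on $\omega|_{B_r(x)}$.
\end{enumerate}
\end{defn}

If $\alpha$ and $\beta$ have spread at most $\ell$ and range $r$, then the pointwise product $\alpha\beta$ and inverse $\alpha^{-1}$ have range $r+\ell$. Controlled QCA thus form a group $\Phi(X)$, on which $G$ acts by
\[
g(\alpha)(\omega)=\lambda_g\,\alpha(g^{-1}\omega)\,\lambda_g^{-1}.
\]

\begin{defn}
Let $\Pi_m$ be the $G$-group of sequences $(\alpha_L)_{L\geq m}$ in $\Phi(X)$ whose spreads are bounded independently of $L$. No uniform bound is imposed on their ranges. Let $\Pi=\operatorname{colim}_m\Pi_m$, where the maps forget the first term.
\end{defn}

We regard sequences as living over $\NN\times X$, with distinct copies of $X$ infinitely far apart. A vertical swap in $\Phi(X)$ means a constant one, and a vertical swap in $\Pi_m$ or $\Pi$ means a sequence of these. Since $G$ is finite, $\Pi^G=\operatorname{colim}_m\Pi_m^G$.

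Adapting the language of~\cite{BE}, a \emph{big family} is a nonempty collection of subsets of a space that is closed under subsets, finite unions and thickenings $U\mapsto U^{+r}$. We write $\langle U\rangle$ for the big family generated by $U$, and $\cU+\cV=\{U\cup V: U\in\cU,\ V\in\cV\}$.

Let $H$ be one of the groups
\begin{equation}\label{eq:list}
\Gamma(X),\quad\Phi(X),\quad\Pi_m,\quad\Pi,\quad\text{or the $G$-fixed subgroup of one of these.}
\end{equation}
For a big family $\cU$ on $X$, or on $\NN\times X$ for sequences, let $H_\cU$ consist of the elements supported over a member of $\cU$. For $\Pi$ and $\Pi^G$ we ask this of some representative. Conjugation by an element of spread at most $\ell$ enlarges a support by at most $\ell$, so $H_\cU$ is normal in $H$. Moreover $H_{\cU\cap\cV}=H_\cU\cap H_\cV$.

\begin{lemma}\label{lem:swap}
Let $H$ be a group in~\eqref{eq:list}, and let $\cU,\cV$ be big families.
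\begin{enumerate}[label=(\alph*),leftmargin=*]
\item For $\gamma\in H$ and finite $F\subset H_\cU$, there is $c\in[H_\cU,H_\cU]$ with $cfc^{-1}=\gamma f\gamma^{-1}$ for all $f\in F$.
\item The normal subgroup of $H_\cU$ generated by its vertical swaps contains $[H_\cU,H_\cU]$.
\item The product $H_\cU H_\cV$ contains the commutator subgroup of $H_{\cU+\cV}$.
\end{enumerate}
\end{lemma}

\begin{proof}
For sequences, we choose representatives and make the choices below for each $L$. This is allowed because vertical swaps have spread zero. They are also $G$-invariant, so the argument applies to the fixed subgroups.

(a) Let $T$ be the union of the supports of the elements of $F$. Let $\sigma\in H_\cU$ be a vertical swap moving $T$ off $T\cup\supp\gamma$. Then $\gamma$ commutes with $\sigma f\sigma$ for $f\in F$, so $c=\gamma\sigma\gamma^{-1}\sigma$ conjugates $f$ to $\gamma f\gamma^{-1}$. By normality, $c\in H_\cU$. Repeating the construction with $c$ in place of $\gamma$ gives a commutator of elements of $H_\cU$.

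(b) Given $\alpha,\beta\in H_\cU$, choose a vertical swap $\sigma\in H_\cU$ such that $\alpha$ and $\sigma\beta\sigma$ have disjoint supports. Then $\alpha$ and $\beta$ commute in any quotient that kills $\sigma$.

(c) A vertical swap over $U\cup V$ is the product of one over $U$ and one over $V$. Since $H_\cU H_\cV$ is normal, the claim follows from (b).
\end{proof}

\section{Homotopy Theory of QCA Groups}\label{sec:homotopy}

\subsection{Plus-Constructions}
For a group $H$, let $K(H)$ be the realization of the Bousfield--Kan completion $\ZZ_\infty BH$. This is a functor to pointed connected spaces, with a natural map $BH\to K(H)$. All equivalences below are weak equivalences. We use three facts from~\cite[I.5.5, II.5.1, V.3]{BK}.
\begin{enumerate}[label=(K\arabic*),leftmargin=*]
\item A homomorphism that is an isomorphism on integral homology induces an equivalence on $K$.
\item If $M\subset H$ is normal and $H$ acts trivially on $H_*(M;\ZZ)$, then $K(M)\to K(H)\to K(H/M)$ is a fibration sequence. In particular, $K$ preserves finite products up to equivalence.
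\item If a plus-construction $BH^+$ is a simple space, then $K(H)\simeq BH^+$ under $BH$. This applies when $H$ is abelian or perfect.
\end{enumerate}
By~\cite[Theorems B and 5.10]{JYa}, the space $B\cQ(X)^+$ is the infinite loop space $K(\bC(X))_1$. Hence (K3) gives $K(\Gamma_0(X))\simeq K(\bC(X))_1$.

Call $H$ \emph{tame} if each inner automorphism agrees, on any given finite set, with conjugation by an element of $[H,H]$. The groups in~\eqref{eq:list} and their subgroups $H_\cU$ are tame by Lemma~\ref{lem:swap}(a).

\begin{lemma}\label{lem:tame}
Let $H$ be tame.
\begin{enumerate}[label=(\alph*),leftmargin=*]
\item If $[H,H]\subset M\subset H$, there is a fibration sequence $K(M)\to K(H)\to K(H/M)\simeq B(H/M)$.
\item The group $[H,H]$ is perfect, and $K(H)\simeq BH^+$. In particular, $\pi_1K(H)=H^{\mathrm{ab}}$.
\end{enumerate}
Moreover, $K$ takes sequential colimits of tame groups to homotopy colimits.
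\end{lemma}

\begin{proof}
Every homology class of $M$ comes from a finitely generated subgroup. On such a subgroup, any element of $H$ acts as an element of $M$ does. So $H$ acts trivially on $H_*(M;\ZZ)$, and (K2) gives (a).

Applying tameness twice, we can write $[\alpha,\beta]=[c,\beta]=[c,c']$ with $c,c'\in[H,H]$. Thus $[H,H]$ is perfect. By (a) and (K3), the space $K(H)$ has fundamental group $H^{\mathrm{ab}}$, and its universal cover has the homology of $[H,H]$. The same is true of $BH^+$, so the induced map $BH^+\to K(H)$ is an equivalence. Finally, a sequential colimit of tame groups is tame, and both $H^{\mathrm{ab}}$ and $H_*([H,H];\ZZ)$ commute with such colimits.
\end{proof}

A subgroup $H'\subset H$ is \emph{absorbing} if, for all finite sets $F'\subset H'$ and $F\subset H$, some $c\in H$ centralizes $F'$ and conjugates $F$ into $H'$. An inclusion of $G$-groups is \emph{$G$-absorbing} if $c$ can always be chosen in $H^G$. Let $\Gamma'(X)$ be defined like $\Gamma(X)$, but with one new index of regular type added to $I$.

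\begin{lemma}\label{lem:absorb}
An absorbing inclusion induces an equivalence on $K(-)$. A $G$-absorbing inclusion also induces an equivalence on $K((-)^G)$ and a bijection on $H^1(G;-)$. Furthermore:
\begin{enumerate}[leftmargin=*]
\item $\Gamma_0(X)\subset\Gamma(X)$ is absorbing;
\item $\Gamma(X)\subset\Gamma'(X)$ is $G$-absorbing;
\item $\Gamma(Y)\subset\Gamma(X)_{\langle Y\rangle}$ is $G$-absorbing for every $Y\subset X$.
\end{enumerate}
\end{lemma}

\begin{proof}
A homology class of $H$ is represented by a cycle involving finitely many elements, and we can conjugate these into $H'$. If a cycle of $H'$ bounds a chain of $H$, we can conjugate the chain into $H'$ while fixing the cycle. Thus the inclusion is a homology isomorphism, and (K1) applies. In the $G$-absorbing case, $(H')^G\subset H^G$ is absorbing too. The same two steps, applied with invariant $c$ to cocycles and to elements relating two cocycles, give the bijection on $H^1$.

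In (1)--(3), let $S$ be the union of the supports of the elements of $F\cup F'$. Take for $c$ a swap that exchanges each site of $S$ unavailable to the smaller group with an available site outside $S$. In (1) the new site has the same dimension and lies over the same point. In (2) it has the same type and lies over the same point. In (3) it has the same type and lies over a point of $Y$ at bounded distance.
\end{proof}

\subsection{Mayer--Vietoris Squares}

\begin{prop}\label{prop:MV}
For $H$ in~\eqref{eq:list} and big families $\cU,\cV$, the square
\[
\begin{tikzcd}
K(H_{\cU\cap\cV})\ar[r]\ar[d]&K(H_\cV)\ar[d]\\
K(H_\cU)\ar[r]&K(H_\cU H_\cV)
\end{tikzcd}
\]
is homotopy cartesian. If the lower right corner is replaced by $K(H_{\cU+\cV})$, the square is homotopy cartesian after looping once.
\end{prop}

\begin{proof}
By Lemma~\ref{lem:swap}(a), the group $H$ acts trivially on the homology of $H_\cU$ and of $H_{\cU\cap\cV}$. By (K2), both rows extend to fibration sequences. These have the same base, since $H_\cV/H_{\cU\cap\cV}\cong H_\cU H_\cV/H_\cU$. This proves the first claim.

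By Lemmas~\ref{lem:swap}(c) and~\ref{lem:tame}(a), the map $K(H_\cU H_\cV)\to K(H_{\cU+\cV})$ is a covering up to homotopy. So the homotopy pullback over its source is a union of components of the homotopy pullback over its target, and the two have the same loop space.
\end{proof}

We will often cut $X\times\ZZ$ into two halves. Put
\begin{equation}\label{eq:halves}
\begin{gathered}
C_+=\Gamma(X\times\ZZ)_{\langle X\times\ZZ_{\geq0}\rangle},\qquad
C_-=\Gamma(X\times\ZZ)_{\langle X\times\ZZ_{\leq0}\rangle},\\
N=C_+\cap C_-=\Gamma(X\times\ZZ)_{\langle X\times\{0\}\rangle}.
\end{gathered}
\end{equation}
The inclusion $\Gamma(X)\subset N$ is $G$-absorbing by Lemma~\ref{lem:absorb}(3).

\begin{lemma}\label{lem:swindle}
The groups $C_\pm$ and $C_\pm^G$ are acyclic. Hence $K(C_\pm)$ and $K(C_\pm^G)$ are contractible.
\end{lemma}

\begin{proof}
We use the usual argument for binate groups~\cite{Ber}. By symmetry, let $C$ be $C_+$ or $C_+^G$. Let $F\subset C$ be a finitely generated subgroup, supported in a thin set $S_0$ over $X\times[-r,\infty)$. Extend $S_0$ to a family of pairwise disjoint copies $S_j$, for $j\in\ZZ$, where $S_j$ has the same types as $S_0$ and is translated by $|j|$ in the $\ZZ$-direction. Their union is thin. The permutation of sites taking each $S_j$ to $S_{j+1}$ defines an element $t\in C$. The formula $s(f)=\prod_{j\geq1}t^jft^{-j}$ defines a homomorphism $s\colon F\to C$ whose image commutes with $F$, and
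\[
t^{-1}s(f)\,t=f\,s(f).
\]

Take homology with coefficients in a field. Let $n\geq1$, and assume that $H_i(C)=0$ for $0<i<n$. A class in $H_n(C)$ comes from some $z\in H_n(F)$. After enlarging $F$, we may assume that the coproduct of $z$ is $z\otimes1+1\otimes z$, since the finitely many other terms vanish in $C$. Applying the homomorphism $F\times F\to C$, $(f,f')\mapsto f\,s(f')$, and using the displayed identity, we get $z+s_*z=s_*z$ in $H_n(C)$. Hence $H_n(C)=0$. As the field was arbitrary, $C$ is acyclic.
\end{proof}

\section{Homotopy Fixed Points of QCA Spaces}\label{sec:descent}

For a $G$-space $Z$, write $Z^{hG}=\Map_G(EG,Z)$. This construction preserves equivalences, loop spaces and homotopy cartesian squares. For a $G$-group $H$, constant maps give a natural comparison map
\[
\delta_H\colon K(H^G)\longrightarrow K(H)^{hG}.
\]
The group $G$ acts trivially on $\Gamma_0(X)$, so Lemma~\ref{lem:absorb}(1) gives
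\begin{equation}\label{eq:borel}
\Map\bigl(BG,K(\bC(X))_1\bigr)\simeq K(\Gamma_0(X))^{hG}\xrightarrow{\ \simeq\ }K(\Gamma(X))^{hG}.
\end{equation}
The map in Theorem~\ref{thm:B} is $\delta_{\Gamma(X)}$, read through~\eqref{eq:borel} and Lemma~\ref{lem:tame}(b). We must therefore show that $\pi_i\delta_{\Gamma(X)}$ is an isomorphism for all $i\geq1$. We deduce this from two lemmas, which are proved in the two subsections that follow.

\begin{lemma}\label{lem:controlled}
If $X$ is locally finite and has finite asymptotic dimension, then $\pi_i\delta_{\Phi(X)}$ is an isomorphism for $i\geq3$.
\end{lemma}

\begin{lemma}\label{lem:retract}
If $X$ is locally finite and $i\geq3$, then the homomorphism $\pi_i\delta_{\Gamma(X)}$ is a retract of $\pi_i\delta_{\Phi(X)}$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
By Lemma~\ref{lem:absorb}(3), we may replace $X$ by a coarsely dense locally finite subspace. Apply Proposition~\ref{prop:MV} to the two halves of $X\times\ZZ$, both for $\Gamma(X\times\ZZ)$ and for its fixed subgroup. Together with Lemmas~\ref{lem:absorb}(3) and~\ref{lem:swindle}, this gives a commutative square
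\[
\begin{tikzcd}
\pi_{i+1}K(\Gamma(X\times\ZZ)^G)\ar[r,"\cong"]\ar[d,"\delta"']&\pi_iK(\Gamma(X)^G)\ar[d,"\delta"]\\
\pi_{i+1}\bigl(K(\Gamma(X\times\ZZ))^{hG}\bigr)\ar[r,"\cong"]&\pi_i\bigl(K(\Gamma(X))^{hG}\bigr)
\end{tikzcd}
\]
for each $i\geq1$. Using it twice identifies $\pi_i\delta_{\Gamma(X)}$ with $\pi_{i+2}\delta_{\Gamma(X\times\ZZ^2)}$. The latter is a retract of an isomorphism, by the two lemmas applied to $X\times\ZZ^2$.
\end{proof}

\subsection{Descent for Controlled QCA}
Homotopy fixed points need not commute with colimits, so we work with skeleta. Choose a model of $EG$ whose skeleta $E_s$ are finite free $G$-complexes. For a $G$-group $H$ and $s\geq0$, put
\[
D_s(H)=\operatorname{hofib}\bigl(K(H^G)\to\Map_G(E_s,K(H))\bigr).
\]
These spaces form a tower whose homotopy limit is the fiber of $\delta_H$. We call $H$ \emph{coinduced} if it is a direct product $\prod_{h\in G}H_h$ of subgroups with $g(H_h)=H_{gh}$.

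\begin{lemma}\label{lem:coinduced}
If $H$ is coinduced, then $\pi_iD_{s+1}(H)\to\pi_iD_s(H)$ is zero for all $i\geq1$ and $s\geq0$.
\end{lemma}

\begin{proof}
Put $Z=K(H_1)$. The projection $H\to H_1$ restricts to an isomorphism on $H^G$. Since $K$ preserves finite products, it also induces a $G$-map $K(H)\to\Map(G,Z)$ that is an equivalence. So $D_s(H)$ is the fiber of the inclusion of constant maps $Z\to\Map(E_s,Z)$. Evaluation at a vertex splits this inclusion, and therefore
\[
\pi_iD_s(H)=\operatorname{coker}\bigl(\pi_{i+1}Z\to\pi_{i+1}\Map(E_s,Z)\bigr).
\]
The inclusion $E_s\to E_{s+1}$ is null-homotopic. Restriction along it thus factors, up to homotopy, through the constant maps.
\end{proof}

Suppose that $X$ is locally finite and has asymptotic dimension at most $d$. For each $L\geq1$, choose families $\cP^L_0,\dots,\cP^L_d$ as in Definition~\ref{def:asdim}, and choose a point $x_P$ in each piece $P$. Define big families on $\NN\times X$ by
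\[
\cU_j=\Bigl\langle\ \bigcup_L\ \bigcup_{P\in\cP_j^L}\{L\}\times P\ \Bigr\rangle,\qquad 0\leq j\leq d.
\]

\begin{lemma}\label{lem:color}
For every big family $\cV\subset\cU_j$, the $G$-group $\Pi_\cV$ is coinduced.
\end{lemma}

\begin{proof}
Represent $\alpha\in\Pi_\cV$ by a sequence of spread at most $\ell$ in which each $\alpha_L$ is supported over the union of the sets $P^{+r}$, for $P\in\cP_j^L$. If $L>2r+\ell$, these sets are more than $\ell$ apart. The automorphism $\alpha_L(\omega)$ and its inverse preserve the algebra over their union, and therefore preserve the algebra over each of them. Thus
\[
\alpha_L(\omega)=\prod_{P\in\cP_j^L}\alpha_{L,P}(\omega),
\]
with $\alpha_{L,P}(\omega)$ supported over $P^{+r}$. For $h\in G$ and $L>2r+\ell$, set
\[
e_h(\alpha)_L(\omega)=\prod_{P\,:\ \omega(x_P)=h}\alpha_{L,P}(\omega).
\]
This has spread at most $\ell$, and its support lies in that of $\alpha_L$. It has finite range, because the pieces of $\cP^L_j$ are uniformly bounded for fixed $L$. The range may grow with $L$, which the definition of $\Pi$ allows. We obtain an element $e_h(\alpha)\in\Pi_\cV$ that does not depend on the representative or on $r$ and $\ell$.

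Any two elements of $\Pi_\cV$ can be factored with a common $r$ for large $L$, and they then multiply piece by piece. It follows that the $e_h$ are idempotent endomorphisms with $\prod_he_h(\alpha)=\alpha$. For $h\neq k$, the images of $e_h$ and $e_k$ commute and $e_he_k$ is trivial. Hence $\Pi_\cV$ is the direct product of the images of the $e_h$. Finally, $(g^{-1}\omega)(x_P)=h$ exactly when $\omega(x_P)=gh$, so $g(e_h(\alpha))=e_{gh}(g(\alpha))$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:controlled}]
Put $\cW_j=\cU_0+\dots+\cU_j$. We claim that
\begin{equation}\label{eq:nil}
\pi_iD_{s+j+1}(\Pi_{\cW_j})\longrightarrow\pi_iD_s(\Pi_{\cW_j})\quad\text{is zero for all }i\geq2,\ s\geq0.
\end{equation}
For $j=0$ this follows from Lemmas~\ref{lem:coinduced} and~\ref{lem:color}. For $j\geq1$, apply Proposition~\ref{prop:MV} to $\Pi$ and to $\Pi^G$, with the families $\cW_{j-1}$ and $\cU_j$. The corresponding square of spaces $\mathbf\Omega D_t$ is then homotopy cartesian for every $t$. For $i\geq2$ we obtain exact sequences
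\[
\pi_iD_t(\Pi_{\cW_{j-1}})\oplus\pi_iD_t(\Pi_{\cU_j})\to\pi_iD_t(\Pi_{\cW_j})\to\pi_{i-1}D_t(\Pi_{\cW_{j-1}\cap\,\cU_j}),
\]
compatible with the maps in the tower. Take a class in the middle term at level $t=s+j+1$. The group $\Pi_{\cW_{j-1}\cap\,\cU_j}$ is coinduced, so the boundary of the class dies at level $s+j$. At that level the class comes from the left term. Both summands there die at level $s$, the first by induction and the second because $\Pi_{\cU_j}$ is coinduced. This proves~\eqref{eq:nil}. Note that $\Pi_{\cW_d}=\Pi$.

By Lemma~\ref{lem:tame}, the spaces $K(\Pi)$ and $K(\Pi^G)$ are the homotopy colimits of the $K(\Pi_m)$ and the $K(\Pi_m^G)$. Since $E_s$ is a finite complex,
\[
\pi_iD_s(\Pi)=\operatorname{colim}_m\pi_iD_s(\Pi_m).
\]
The diagonal maps $\Phi(X)\to\Pi_m$ are compatible as $m$ varies, and each has an equivariant left inverse given by the first term. Hence $\pi_iD_s(\Phi(X))\to\pi_iD_s(\Pi)$ is injective. By~\eqref{eq:nil} with $j=d$, the map
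\[
\pi_iD_{s+d+1}(\Phi(X))\longrightarrow\pi_iD_s(\Phi(X))
\]
is zero for all $i\geq2$ and $s\geq0$. These towers therefore have vanishing $\lim$ and $\lim^1$. The Milnor sequence shows that the fiber of $\delta_{\Phi(X)}$ has trivial $\pi_i$ for $i\geq2$, and the lemma follows.
\end{proof}

\subsection{Quantizing the Control}\label{subsec:quantize}
Let $X$ be locally finite. Put $\cR=\bigotimes_{x\in X}\End(\FF[G])$, with its regular onsite action, and let $\cD\subset\cR$ be the diagonal subalgebra. The commutant of $\cD$ in $\cA\otimes\cR$ is $\cA\otimes\cD$. We identify it with the algebra of functions $f\colon\Omega\to\cA$ that depend on finitely many coordinates. The action of $G$ becomes $(gf)(\omega)=\lambda_g(f(g^{-1}\omega))$.

We use the following observation here and in Section~\ref{sec:classification}. Suppose that commuting invertible observables $w_t$ have supports of uniformly bounded diameter, and that only finitely many of these supports meet any bounded set. Then $\prod_t\Ad w_t$ is an automorphism of finite spread. Indeed, on a given observable it acts through those $w_t$ that overlap it.

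\begin{proof}[Proof of Lemma~\ref{lem:retract}]
We omit $X$ from the notation. The group $\Gamma'$ acts on $\cA\otimes\cR$. Let $\widetilde\Gamma\subset\Gamma'$ be the subgroup fixing $\cD$ pointwise. The composite of the inclusions of $G$-groups
\[
\Gamma\subset\widetilde\Gamma\subset\Gamma'
\]
is $G$-absorbing by Lemma~\ref{lem:absorb}(2). So $\pi_i\delta_\Gamma$ is a retract of $\pi_i\delta_{\widetilde\Gamma}$, and it remains to compare $\widetilde\Gamma$ with $\Phi$.

An element $\alpha\in\widetilde\Gamma$ restricts to a $\cD$-linear automorphism of $\cA\otimes\cD$. Hence
\[
p(\alpha)(\omega)(a)=\alpha(a\otimes1)(\omega)
\]
defines a $G$-equivariant homomorphism $p\colon\widetilde\Gamma\to\Phi$. The spread of $\alpha$ bounds both the spread and the range of $p(\alpha)$.

\emph{The kernel of $p$ is central.} Let $\alpha\in\widetilde\Gamma$ and $\beta\in\ker p$. Since $\beta$ fixes $\cA\otimes\cD$ pointwise, $\alpha\beta$ and $\beta\alpha$ agree there. Let $u$ be a permutation matrix in one factor of $\cR$. It normalizes $\cD$, so $z_\alpha=\alpha(u)u^{-1}$ commutes with $\cD$ and lies in $\cA\otimes\cD$. The element $z_\beta=\beta(u)u^{-1}$ commutes with $\cA$ as well, and so lies in $\cD$. Therefore
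\[
\alpha\beta(u)=z_\beta z_\alpha u=z_\alpha z_\beta u=\beta\alpha(u).
\]
Together with $\cA\otimes\cD$, the matrices $u$ generate $\cA\otimes\cR$. Thus $\alpha\beta=\beta\alpha$.

\emph{We have $p(\widetilde\Gamma)\supset[\Phi,\Phi]$ and $p(\widetilde\Gamma^G)\supset[\Phi^G,\Phi^G]$.} By Lemma~\ref{lem:swap}(b), it suffices to lift $\gamma\sigma\gamma^{-1}$ for each vertical swap $\sigma$ and each $\gamma\in\Phi$, and to do so invariantly when $\gamma$ is invariant. Write $\sigma=\prod_t\Ad w_t$, where the $w_t$ are the flip operators of the exchanged pairs of sites. Define $\widetilde w_t\in\cA\otimes\cD$ by
\[
\widetilde w_t(\omega)=\gamma(\omega)(w_t).
\]
These are commuting involutions. Each lies within a uniformly bounded distance of $w_t$, and all lie in one thin set of sites. Hence $\prod_t\Ad\widetilde w_t$ belongs to $\widetilde\Gamma$, and $p$ sends it to $\gamma\sigma\gamma^{-1}$. Each $w_t$ is $G$-invariant, so if $\gamma$ is invariant then so is each $\widetilde w_t$.

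By (K2) and (K3), the fiber of $K(\widetilde\Gamma)\to K(p(\widetilde\Gamma))$ is $B(\ker p)$. By Lemma~\ref{lem:tame}(a), the map $K(p(\widetilde\Gamma))\to K(\Phi)$ has discrete fiber. So $\mathbf\Omega^3K(\widetilde\Gamma)\to\mathbf\Omega^3K(\Phi)$ is an equivalence, and it remains one on homotopy fixed points. The same reasoning shows that $\mathbf\Omega^3K(\widetilde\Gamma^G)\to\mathbf\Omega^3K(\Phi^G)$ is an equivalence. Thus $p$ identifies $\pi_i\delta_{\widetilde\Gamma}$ with $\pi_i\delta_\Phi$ for $i\geq3$.
\end{proof}

\section{Classification of QCA Representations}\label{sec:classification}

We now turn to Theorem~\ref{thm:A}. We will realize each QCA representation on $X$ as the boundary of a symmetric QCA on $X\times\ZZ$, and then apply Theorem~\ref{thm:B} to $X\times\ZZ$. The additional input is the next lemma, which is proved in Section~\ref{subsec:inverse}. We keep the notation~\eqref{eq:halves}.

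\begin{lemma}\label{lem:bound}
If $X$ is locally finite and has finite asymptotic dimension, then every class in $H^1(G;N)$ becomes trivial in $H^1(G;C_+)$ and in $H^1(G;C_-)$.
\end{lemma}

\subsection{The Bulk--Boundary Argument}
We need two standard facts. First, for a $G$-group $H$, the space $(BH)^{hG}$ has $\pi_0=H^1(G;H)$, and its fundamental group at the base point is $H^G$. Second, let $Z$ be the homotopy pullback of pointed maps $Z_+\to Z_0\leftarrow Z_-$. Then the boundary map $\partial\colon\pi_1Z_0\to\pi_0Z$ induces a bijection from the double cosets $\pi_1Z_+\backslash\pi_1Z_0/\pi_1Z_-$ onto the set of components of $Z$ lying over the base components of both $Z_+$ and $Z_-$.

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Free and based homotopy classes of maps into a connected infinite loop space agree. So Proposition~\ref{prop:cocycle} and~\eqref{eq:borel} identify $\varphi\mapsto[\varphi^{\st}]$ with the natural map
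\[
H^1(G;\Gamma(X))\longrightarrow\pi_0\bigl(K(\Gamma(X))^{hG}\bigr).
\]
As $[\varphi^{\st}]$ is additive, it suffices to show that this map is bijective. By Lemma~\ref{lem:absorb}(3), we may assume that $X$ is locally finite, and we may then replace $\Gamma(X)$ by $N$.

Put $H=\Gamma(X\times\ZZ)$ and $M=C_+C_-$. Since $N=C_+\cap C_-$, the space $BN$ is the homotopy pullback of $BC_+\to BM\leftarrow BC_-$. By Proposition~\ref{prop:MV}, the same holds with $K$ in place of $B$. Taking homotopy fixed points gives a commutative square
\begin{equation}\label{eq:boundary}
\begin{tikzcd}
M^G\ar[r,"\partial"]\ar[d]&H^1(G;N)\ar[d]\\
\pi_1\bigl(K(M)^{hG}\bigr)\ar[r,"\partial"]&\pi_0\bigl(K(N)^{hG}\bigr).
\end{tikzcd}
\end{equation}
The top map is surjective by Lemma~\ref{lem:bound}, and its fibers are the cosets of the normal subgroup $C_+^GC_-^G$. The bottom map is bijective because $K(C_\pm)$ is contractible.

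We next examine the left map. By Lemma~\ref{lem:swap}(c), $[H^G,H^G]\subset C_+^GC_-^G$. Equality holds, since the acyclic groups $C_\pm^G$ are perfect. Theorem~\ref{thm:B} for $X\times\ZZ$, in degree one, therefore says that
\[
H^G\longrightarrow\pi_1\bigl(K(H)^{hG}\bigr)
\]
is surjective with kernel $C_+^GC_-^G$. Also $M\supset[H,H]$. Taking homotopy fixed points in Lemma~\ref{lem:tame}(a) gives an exact sequence
\[
1\to\pi_1\bigl(K(M)^{hG}\bigr)\to\pi_1\bigl(K(H)^{hG}\bigr)\to(H/M)^G.
\]
The preimage in $H^G$ of the subgroup on the left is $H^G\cap M=M^G$. Hence the left map of~\eqref{eq:boundary} is surjective with kernel $C_+^GC_-^G$.

Both terms in the right column of~\eqref{eq:boundary} are thus identified with $M^G/C_+^GC_-^G$, compatibly with the map between them. That map is therefore bijective.
\end{proof}

\subsection{Inverting a QCA Representation}\label{subsec:inverse}
Lemma~\ref{lem:bound} comes from an Eilenberg swindle, for which we need inverses in $\Rep_G(X)$. These can be written down explicitly.

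\begin{prop}\label{prop:inverse}
Let $X$ be locally finite and have asymptotic dimension at most $d$. For every QCA representation $\varphi$ of $G$ on $X$, there is a QCA representation $\psi$ such that $\varphi\otimes\psi$ is conjugate by a QCA to a linearly onsite representation.
\end{prop}

\begin{proof}
Let $\varphi$ act on $A=\cA(X,q)$, with every $\varphi_g$ of spread at most $\ell>0$. Put $R=(2d+1)\ell$. Take a cover as in Definition~\ref{def:asdim} with $L=2R+2\ell$, and thicken its pieces by $R$. We obtain families $\cP_0,\dots,\cP_d$ of uniformly bounded pieces. Distinct pieces in one family are more than $2\ell$ apart, and every ball of radius $R$ lies in some piece. Choose a point $x_P$ in each piece $P$.

\emph{Step 1: moving $A$ into ancillas.} Let $A_0,\dots,A_d$ be copies of $A$, and put $A'=A_0\otimes\dots\otimes A_d$. Let $\varphi$ act on $A\otimes A'$ through the first factor. For $P\in\cP_k$, let $\sigma_P$ exchange the parts of $A$ and $A_k$ that lie over $P$. For $\omega\in\Omega$, define
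\[
\tau_k(\omega)=\prod_{P\in\cP_k}\varphi_{\omega(x_P)}\,\sigma_P\,\varphi_{\omega(x_P)}^{-1}.
\]
The factors are supported over the disjoint sets $P^{+\ell}$. So $\tau_k(\omega)$ is an automorphism of spread at most $2\ell$, which involves only $A$ and $A_k$. It satisfies
\begin{equation}\label{eq:tau}
\tau_k(g\omega)=\varphi_g\,\tau_k(\omega)\,\varphi_g^{-1}.
\end{equation}

Let $j_\omega$ be the restriction of $\tau_d(\omega)\cdots\tau_0(\omega)$ to $A$. We claim that $j_\omega(A)\subset A'$. Take $a\in A$ supported at a point $x$, and choose $k$ and $P\in\cP_k$ with $B_R(x)\subset P$. Put $h=\omega(x_P)$. The element $a'=\tau_{k-1}(\omega)\cdots\tau_0(\omega)(a)$ lies in $A\otimes A_0\otimes\dots\otimes A_{k-1}$, over $B_{2k\ell}(x)$. Then $\varphi_h^{-1}(a')$ lies in the same algebra, over $B_{(2k+1)\ell}(x)\subset P$. So $\sigma_P$ carries it into the part of $A_0\otimes\dots\otimes A_k$ over $P$. There it is fixed by $\varphi_h$, by the other factors of $\tau_k(\omega)$, and by all later $\tau_{k'}(\omega)$. This proves the claim.

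\emph{Step 2: an equivariant embedding.} Since $\varphi$ acts trivially on $A'$, equation~\eqref{eq:tau} gives $j_{g\omega}\circ\varphi_g=j_\omega$. For $a$ supported at $x$, the element $j_\omega(a)$ depends only on the values of $\omega$ within a uniformly bounded distance of $x$. In the notation of Section~\ref{subsec:quantize}, the formula $j(a)(\omega)=j_\omega(a)$ therefore defines a unital homomorphism of finite spread
\[
j\colon A\longrightarrow A'\otimes\cD\subset A'',\qquad A''=A'\otimes\cR.
\]
Let $\rho$ be the linearly onsite action on $A''$ that is trivial on $A'$ and regular on $\cR$. Then
\[
\rho_g(j(a))(\omega)=j_{g^{-1}\omega}(a)=j_\omega(\varphi_ga),
\]
so $\rho_g\circ j=j\circ\varphi_g$.

\emph{Step 3: splitting off $\varphi$.} Let $w_x\in A\otimes A''$ be the image under $\mathrm{id}\otimes j$ of the flip operator in $M_{q(x)}(\FF)\otimes M_{q(x)}(\FF)$. These are commuting involutions, and each $w_x$ lies within a uniformly bounded distance of $x$. Thus $\kappa=\prod_x\Ad w_x$ is a QCA with $\kappa^2=1$, and it exchanges $a\otimes1$ with $1\otimes j(a)$. Put $\theta_g=\kappa(\mathrm{id}\otimes\rho_g)\kappa$. Then
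\[
\theta_g(a\otimes1)=\kappa\bigl(1\otimes j(\varphi_ga)\bigr)=\varphi_g(a)\otimes1.
\]
So $\theta_g$ preserves $A\otimes1$, and hence also its commutant $1\otimes A''$. It follows that $\theta=\varphi\otimes\psi$ for a QCA representation $\psi$ on $A''$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:bound}]
By symmetry it suffices to treat $C_+$. By Lemma~\ref{lem:absorb}(3) and Proposition~\ref{prop:cocycle}, any class is represented by a QCA representation $\varphi$ placed on a set $S$ of trivial sites over $X$. Take $\psi$ from Proposition~\ref{prop:inverse} and place it away from $S$. By Proposition~\ref{prop:cocycle}, there is $b\in\Gamma(X)$ with
\[
\varphi_g\psi_g=b^{-1}g(b).
\]
Let $T$ be a thin set, disjoint from $S$, such that $T$ contains the placement of $\psi$ and $S\cup T$ contains $\supp b$. We write a superscript $(n)$ for the translate to $X\times\{n\}$.

Let $b_1\in C_+$ act as a copy of $b$ on $S^{(n)}\cup T^{(n)}$ for each $n\geq0$. Let $b_2\in C_+$ act as a copy of $b$ on $S^{(n+1)}\cup T^{(n)}$ for each $n\geq0$. Then
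\[
b_1^{-1}g(b_1)=\prod_{n\geq0}\varphi_g^{(n)}\psi_g^{(n)}
=\varphi^{(0)}_g\prod_{n\geq0}\varphi_g^{(n+1)}\psi_g^{(n)}
=b_2^{-1}\varphi_g^{(0)}g(b_2).
\]
The last step uses that the support of $b_2$ avoids $S^{(0)}$. Hence $\varphi^{(0)}$ is trivial in $H^1(G;C_+)$.
\end{proof}

\section{Lattice Anomalies and Computations}\label{sec:computations}

\subsection{Blends}
Write $\ZZ^n=X\times\ZZ$ with $X=\ZZ^{n-1}$. A \emph{blend} from $\varphi$ to $\varphi'$ is a QCA representation $\theta$ with the following property, for some $m$. Its spin system and its action on observables agree with those of $\varphi$ over $X\times\ZZ_{<-m}$, and with those of $\varphi'$ over $X\times\ZZ_{>m}$.

\begin{proof}[Proof of Corollary~\ref{cor:C}]
Given a blend $\theta$, place $\varphi,\theta,\varphi'$ so that they use the same site wherever their dimensions agree. Then $\varphi$ and $\theta$ define the same homomorphism $G\to\Gamma(\ZZ^n)/C_+$. Since $C_+$ is acyclic, the quotient map $\Gamma(\ZZ^n)\to\Gamma(\ZZ^n)/C_+$ is a homology isomorphism. By (K1) and Lemma~\ref{lem:absorb}(1), we get $[\varphi^{\st}]=[\theta^{\st}]$. Using $C_-$ gives $[\theta^{\st}]=[(\varphi')^{\st}]$. By Theorem~\ref{thm:A}, $\varphi$ and $\varphi'$ are stably conjugate.

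The converse is noted in~\cite{TLE}; here is the argument. Suppose that $\beta$ conjugates $\varphi\otimes\rho$ to $\varphi'\otimes\rho'$. Add a copy of the right half of the system, with trivial action, and let $\sigma$ swap the right half with this copy. The QCA $c=\beta\sigma\beta^{-1}\sigma$ is the identity far to the left and is $\beta\otimes\beta^{-1}$ far to the right. So $c(\varphi\otimes\rho\otimes1)c^{-1}$ is a blend from $\varphi\otimes\rho$ to $\varphi'\otimes\rho'\otimes1$. Each ancilla factor far from the wall is invariant. Deleting these factors leaves a blend from $\varphi$ to $\varphi'$.

The last assertion now follows from Theorem~\ref{thm:A}.
\end{proof}

\subsection{Obstruction Classes}
We use the homotopy groups recorded in~\cite[Table~1 and \S5.2]{JYb}. Write $\pi_i=\pi_iK(\bC(\ZZ^n))_1$. In all cases, $\pi_i$ is a rational vector space for $i>n+2$. In the unitary case with $n\geq2$,
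\begin{equation}\label{eq:groups}
\pi_{n-1}=0,\qquad\pi_n=\QQ_{>0},\qquad\pi_{n+1}=0,\qquad\pi_{n+2}=\QQ/\ZZ\oplus W,
\end{equation}
where $W$ is a rational vector space. The first equality rests on the triviality of two-dimensional unitary QCA~\cite{FH}.

\begin{cor}
Let $G$ be finite and let $\varphi$ be a QCA representation of $G$ on $\ZZ^n$.
\begin{enumerate}[leftmargin=*]
\item The representation $\varphi$ is stably linearizable if and only if the successive lifts defining the universal obstruction classes of~\cite{JYb} can be chosen so that $u_1(\varphi),\dots,u_{n+2}(\varphi)$ vanish.
\item It is stably linearizable if and only if its restriction to each Sylow subgroup is.
\item The tensor product of $|G|^{n+2}$ copies of $\varphi$ is stably linearizable.
\end{enumerate}
\end{cor}

\begin{proof}
By Theorem~\ref{thm:A}, each claim is a statement about $[\varphi^{\st}]$. The groups $H^i(G;\pi_i)$ are killed by $|G|$ for $i\geq1$, and they vanish for $i>n+2$. Claim (3) follows from the Postnikov filtration. Claim (1) follows because $\varphi^{\st}$ is null-homotopic exactly when the lifts can be chosen with all $u_i(\varphi)\in H^i(G;\pi_i)$ zero~\cite[\S4.2]{JYb}.

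For (2), choose a Sylow subgroup $G_p$ for each prime $p$ dividing $|G|$. The transfers and the inclusions give maps
\[
\Sigma^\infty BG\longrightarrow\bigvee_p\Sigma^\infty BG_p\longrightarrow\Sigma^\infty BG.
\]
On homology the composite is multiplication by $\sum_p[G:G_p]$, which is prime to $|G|$. So the composite is an equivalence, and restriction to the Sylow subgroups is injective in every reduced cohomology theory.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:D}]
Let $Z_n$ be the $(n-1)$-connected cover of $K(\bC(\ZZ^n))_1$. The rational homotopy groups above degree $n+2$ do not affect maps out of $BG$. By~\eqref{eq:groups}, one stable $k$-invariant remains, and it lies in $H^3(H\QQ_{>0};\QQ/\ZZ\oplus W)$. This group vanishes by~\cite[\S5.1]{JYb}. Since $H^{n+2}(G;\QQ/\ZZ\oplus W)\cong H^{n+2}(G;U(1))$, we obtain
\[
[BG,Z_n]\cong H^n(G;\QQ_{>0})\oplus H^{n+2}(G;U(1)).
\]
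For $n=2$, the space $Z_2$ is all of $K(\bC(\ZZ^2))_1$. For $n=3$, there is a fibration sequence
\[
Z_3\longrightarrow K(\bC(\ZZ^3))_1\longrightarrow B\bigl(\cQ(\ZZ^3)^{\mathrm{ab}}\bigr).
\]
Take based homotopy classes of maps from $BG$. The loop space of the base is discrete, so the resulting sequence is exact on the left. Theorem~\ref{thm:A} finishes the proof.
\end{proof}

\begin{remark}
On $\ZZ^2$, the degree-two component is the class $u_2$, which is computed by truncation along a line in~\cite[Appendix~A]{JYb}. We have not compared the degree-four component with the explicit cocycles of~\cite{KXa,KS}.
\end{remark}

\subsection{Symmetric QCA}
A \emph{symmetric circuit} is a finite product of layers $\prod_j\Ad u_j$ in $\Gamma(X)$, where the $u_j$ are $G$-invariant invertible observables over disjoint, uniformly bounded sets. Recall from~\cite{JYa} the QCA space $\mathbf Q(X)=\mathbf\Omega K(\bC(X))_1$.

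\begin{cor}
For $G$ finite and $n\geq1$, the quotient of $\Gamma(\ZZ^n)^G$ by the symmetric circuits is isomorphic to $\pi_0\mathbf Q(\ZZ^n)\oplus[BG,\mathbf Q(\ZZ^n)]_*$.
\end{cor}

\begin{proof}
By Theorem~\ref{thm:B} in degree one, the stated group is the abelianization of $\Gamma(\ZZ^n)^G$. It remains to identify the commutator subgroup. Each layer of a symmetric circuit splits into a left and a right part, so it lies in $C_+^GC_-^G$. We saw in the proof of Theorem~\ref{thm:A} that this product is the commutator subgroup.

Conversely, by Lemma~\ref{lem:swap}(b), each commutator is a product of conjugates of vertical swaps. Such a conjugate has the form $\prod_{x\in\ZZ^n}\Ad u_x$, with commuting invariant $u_x$ supported over $B_\ell(x)$ for some integer $\ell$. Sorting the points $x$ by their residues modulo $2\ell+1$ writes it as a symmetric circuit.
\end{proof}

For $n=2$ in the unitary case, this group is $H^3(G;U(1))$; compare the work on symmetric entanglers in~\cite{BDDCb}.

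\subsection{Infinite Groups}
Finally, we show that Theorem~\ref{thm:A} does not extend to all the groups allowed in Theorem~\ref{thm:JY}. As observed in~\cite{TLE}, the elements of a stably linearizable representation have uniformly bounded spread. Twice the spread of the conjugating QCA is such a bound.

\begin{example}[Finitary permutations]\label{ex:infinite}
Let $G$ be the group of finitely supported permutations of $\ZZ_{\geq0}$, acting on a chain of qubits on $\ZZ$ by permuting the sites. This group is locally finite, and hence rationally acyclic. The representation $\varphi$ lands in the subgroup of $\cQ(\ZZ)$ supported within a bounded distance of $\ZZ_{\geq0}$. That subgroup is acyclic, by the proof of Lemma~\ref{lem:swindle}, so $\varphi^{\st}$ is null-homotopic. But the transposition of $0$ and $k$ has spread $k$, so $\varphi$ is not stably linearizable.
\end{example}

\end{document}
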